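\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hit}{hit}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{A ballisticity condition without rate\\ for planar random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random walk in a uniformly elliptic i.i.d.\ environment. Sznitman's conditions $(T)_\gamma$ require the probability of leaving a slab through its back side to decay stretched exponentially in the width. Polynomial decay of high enough degree, and also almost sure directional transience, are known to imply the strongest of them, condition $(T)$. Here we prove that in dimension two no decay has to be assumed. There are absolute constants $\eps_0>0$ and $A>1$ such that $(T)$ holds as soon as this probability is at most $\eps_0$ for one direction and for all widths in one window $[L,L^A]$ with $L$ large. In particular, the probability either decays exponentially or does not tend to zero. We verify the effective criterion by combining a seed estimate, obtained from intersections of planar paths, with a dichotomy for lateral crossings.
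\end{abstract}

\section{Introduction}

We ask how much has to be known about exit probabilities from slabs in order to deduce Sznitman's ballisticity conditions for random walk in random environment. An \emph{environment} $\omega$ assigns to each $x\in\Z^d$ a probability vector $(\omega(x,e))_{|e|=1}$. Under $\P$ these vectors are i.i.d.\ and \emph{uniformly elliptic}: for some $\kappa>0$,
\[
\P\big(\omega(0,e)\ge\kappa\text{ for all }|e|=1\big)=1 .
\]
The \emph{quenched law} $P_{x,\omega}$ is that of the Markov chain $(X_n)$ started at $x$ with these transition probabilities. The \emph{annealed law} is $P_x:=\E P_{x,\omega}$. We write $T_D$ for the exit time from a set $D$.

Let $l\in\mathbb S^{d-1}$. The walk is \emph{transient in direction $l$} if $X_n\cdot l\to\infty$ $P_0$-a.s., and \emph{ballistic in direction $l$} if $\liminf X_n\cdot l/n>0$ $P_0$-a.s. Put $U_{l,b,L}:=\{x:-bL<x\cdot l<L\}$. For $\gamma\in(0,1]$, condition $(T)_\gamma|l$ asks that
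\[
\limsup_{L\to\infty}L^{-\gamma}\log P_0\big(X_{T_{U_{l',b,L}}}\cdot l'<0\big)<0
\]
for all $b>0$ and all $l'$ near $l$. Condition $(T)|l$ is $(T)_1|l$, and $(T')|l$ means that $(T)_\gamma|l$ holds for all $\gamma<1$. Sznitman \cite{Sz01,Sz02} proved that $(T')$ implies ballisticity and a central limit theorem, and that $(T)_\gamma$ implies $(T')$ when $\gamma>1/2$.

The hypothesis of the last implication has been weakened several times. Drewitz and Ram\'irez \cite{DR11} reached $\gamma>\gamma_d$, where $\gamma_2\approx0.387$, and then every $\gamma>0$ for $d\ge4$ \cite{DR12}. Berger, Drewitz and Ram\'irez \cite{BDR14} showed that polynomial decay of degree $15d+5$ suffices for all $d\ge2$. Guerra's preprint \cite{Gu20} lowers the degree to $d-1$, through a criterion that involves a supremum over starting points. Guerra and Ram\'irez \cite{GR20} proved that $(T')$ implies $(T)$. Recently OpenAI \cite{OAI26} proved that transience in a direction implies ballisticity for $d\ge2$, and Ram\'irez, Rolla, Sabot and Weng \cite[Corollary 5]{RRSW26} deduced from that proof that it implies $(T)$.

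Each of these results assumes either a rate of decay or almost sure transience. None of them excludes, for instance, that
\[
p_l(L):=P_0\big(X_{T_{U_{l,1,L}}}\cdot l<0\big)
\]
behaves like $1/\log L$ for a walk which returns to the half-space $\{x\cdot l\le0\}$ infinitely often. The natural end point of this line of work is the following statement, whose one-dimensional version appears in \cite{Gu20}.

\begin{conjecture}\label{conj}
Let $d\ge2$ and $l\in\mathbb S^{d-1}$. If $p_l(L)\to0$ as $L\to\infty$, then $(T)|l$ holds.
\end{conjecture}

Our main result is a stronger, finite-size form of this statement in the plane.

\begin{thm}\label{main}
Let $d=2$. There are absolute constants $\eps_0>0$ and $A>1$, and a constant $L_0$ depending only on $\kappa$, with the following property. If $l\in\mathbb S^1$, $L\ge L_0$ and
\begin{equation}\label{hyp}
p_l(t)\le\eps_0\qquad\text{for all }t\in[L,L^A],
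\end{equation}
then $(T)|l$ holds.
\end{thm}

\begin{cor}\label{cor}
For $d=2$ and $l\in\mathbb S^1$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\limsup_{L\to\infty}p_l(L)<\eps_0$;
\item[(b)] $\lim_{L\to\infty}p_l(L)=0$;
\item[(c)] the walk is transient in direction $l$;
\item[(d)] $(T)_\gamma|l$ holds for some $\gamma\in(0,1]$;
\item[(e)] $(T)|l$ holds.
\end{enumerate}
\end{cor}

\begin{remark}
Simple random walk has $p_l\equiv1/2$, so the bound in \eqref{hyp} cannot be weakened except in the value of the constant. Corollary \ref{cor} contains the planar case of the results of \cite{OAI26,RRSW26} just quoted, and its proof does not use them. We do not prove Conjecture \ref{conj} for $d\ge3$. We also do not know whether a single scale $t$ suffices in \eqref{hyp}.
\end{remark}

Two obstacles arise when no rate is available. First, $\eps_0$ is far too large for a union bound over starting points. We show instead that one site from which the walk is likely to move backwards forces a positive proportion of such sites. This gives a seed estimate which is uniform in the starting point. Second, rare regions may reflect the walk many times. At each scale we therefore distinguish two cases. If lateral crossings are cheap, the walk can go around these regions and we conclude at once. If they are expensive, the quenched cost of moving backwards grows from one scale to the next, until it exceeds the strength of the reflecting regions.

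Comparing two planar walks up to their first intersection is an idea of Zerner and Merkl \cite{ZM01}; see also \cite{Ze07}. The renormalization with one bad region per scale follows \cite{BDR14}. The restart at stopping levels in subsection \ref{ss:escape} is a variant of the inverse moment argument in \cite[Section 2]{OAI26}.

In section \ref{s:prelim} we recall the effective criterion, state four estimates, and derive Theorem \ref{main} from them. Section \ref{s:exit} contains the proofs of these estimates.

\section{Preliminaries and proof of Theorem \ref{main}}\label{s:prelim}

From now on $d=2$ and $l$ is fixed. Subsection \ref{ss:eff} recalls the effective criterion. In subsection \ref{ss:boxes} we introduce boxes adapted to the walk and state Lemmas \ref{poly}--\ref{escape}. Subsection \ref{ss:renorm} shows how a single suitable box yields the effective criterion, and subsection \ref{ss:proof} finds such a box.

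The letters $c,C$ denote positive absolute constants which may change from line to line. We use three further parameters, chosen in this order: a large absolute integer $K$, on which $c$ and $C$ do not depend; the small constant $\eps_0$; and finally $L_0=L_0(\kappa)$. The symbol $o(1)$ refers to $L\to\infty$ and is uniform for given $\kappa$.

\subsection{The effective criterion}\label{ss:eff}

Let $l^\perp$ be a unit vector orthogonal to $l$, and let
\[
\mathcal B:=\{x\in\Z^2:-(\Lambda-2)<x\cdot l<\Lambda+2,\ |x\cdot l^\perp|<\tilde\Lambda\}.
\]
Let $\partial_+\mathcal B$ be the part of its outer boundary on which $x\cdot l\ge\Lambda+2$ and $|x\cdot l^\perp|<\tilde\Lambda$, and put
\[
\rho:=\frac{P_{0,\omega}(X_{T_{\mathcal B}}\notin\partial_+\mathcal B)}{P_{0,\omega}(X_{T_{\mathcal B}}\in\partial_+\mathcal B)} .
\]

\begin{thm}[Sznitman \cite{Sz02}; Guerra and Ram\'irez \cite{GR20}]\label{eff}
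There are absolute constants $C_1,C_2$ such that $(T')|l$ holds whenever
\[
C_1\Big(\log\frac1\kappa\Big)^3\,\tilde\Lambda\,\Lambda^4\,\E\rho^\alpha<1
\]
for some $\alpha\in[0,1]$, $\Lambda\ge C_2$ and $3\sqrt2\le\tilde\Lambda<\Lambda^3$. Moreover, $(T')|l$ implies $(T)|l$.
\end{thm}

\subsection{Boxes and quenched exit estimates}\label{ss:boxes}

We call $y(x):=x\cdot l$ the \emph{height} of $x$, and put $\xi_s(x):=x\cdot l^\perp-s\,y(x)$ for $s\in\R$. A \emph{box} is a parallelogram
\[
R=R(t,w,s):=\{x\in\R^2:|y(x)|<t,\ |\xi_s(x)|<w\}.
\]
In the \emph{coordinates of $R$} the point $x$ is $(\xi_s(x)/w,\,y(x)/t)$. When working in these coordinates we denote them by $(\xi,y)$, and measure distances in the maximum norm $\|\cdot\|_R$. The \emph{mesh} of $R$ is $\max_{|e|=1}\|e\|_R$. The stretched box $R(vt,uw,s)$ is denoted by $R[u,v]$.

For a site $x$ and $r>0$ let
\begin{align*}
f_R(x)&:=P_{x,\omega}\big(y(X_{T_{x+R}})<y(x)+t\big),\\
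q_r(x)&:=P_{x,\omega}(\text{the height rises by $r$ before it drops by $r$}).
\end{align*}
Thus $f_R(x)$ is the probability of not leaving $x+R$ through the top. We say that $R$ is \emph{$(B,\eta)$-good} if
\[
\P\Big(\max_{x\in z+R}f_R(x)>e^{-B}\Big)\le\eta\qquad\text{for all }z\in\R^2,
\]
and that $R$ has \emph{escape bound $B$} if
\[
\P\Big(\min_{x\in z+R}q_{nt}(x)<e^{-Bn}\Big)\le e^{-\sqrt n}\qquad\text{for all }z\in\R^2,\ n\ge K^{1/4}.
\]
Applying the strong Markov property at $n$ successive exits gives the following \emph{iteration bound}. Suppose $R$ is $(B,\eta)$-good with mesh at most $1$, and let $n\in\N$ and $z\in\R^2$. Outside an event of probability $Cn^2\eta$, for all $x\in z+R[n,n]$,
\begin{equation}\label{iter}
P_{x,\omega}\left(\begin{array}{c}\text{the height rises by $nt$ before it drops by $t$,}\\ \text{and meanwhile $\xi_s$ changes by at most $2nw$}\end{array}\right)\ge1-ne^{-B}.
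\end{equation}

Our first estimate does not require \eqref{hyp}.

\begin{lem}\label{poly}
There is an absolute integer $a\ge4$ such that, for all $t$ larger than a constant depending on $\kappa$,
\[
P_0\Big(\max_{n\le T_{U_{l,1,t}}}|X_n\cdot l^\perp|\ge t^{a-2}\Big)\le\frac1{10}.
\]
\end{lem}

For the rest of this subsection assume \eqref{hyp} with $A:=500a^2$. Put $t_j:=K^j$, and let $j_0$ be the least index with $t_{j_0}\ge5L$. We only consider $j_0\le j\le200a^2j_0$. For these indices both $t_j/5$ and $t_j$ lie in $[L,L^A]$. Define
\[
\psi_j(w,s):=P_0\Big(\max_{n\le T_{U_{l,1,t_j}}}|\xi_s(X_n)|\ge w\Big),\qquad
w_j:=\tfrac32\inf\big\{w:\psi_j(w,s)\le0.1\text{ for some }s\big\}.
\]
Choose $s_j$ with $\psi_j(w_j,s_j)\le0.1$, and put $R_j:=R(t_j,w_j,s_j)$ and $\|\cdot\|_j:=\|\cdot\|_{R_j}$. Then
\begin{equation}\label{shape}
\E f_{R_j}(0)\le0.2,\qquad \psi_j(w_j/2,s)>0.1\ \text{ for all }s,\qquad w_j\le t_j^{a-1}.
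\end{equation}
A strip of Euclidean width $M$, in any direction, is left within $2M+2$ steps with probability at least $\kappa^{2M+2}$. Leaving $U_{l,1,t_j}$ takes at least $t_j$ steps. Hence $w_j/(1+|s_j|)\to\infty$, so \emph{the mesh of $R_j$ is $o(1)$}. A unit square in the coordinates of $R_j$ therefore contains $(1+o(1))t_jw_j$ sites. Points used as starting sites or translation vectors are tacitly rounded to $\Z^2$.

Let $i\le j$. Clearly $w_i\le w_j$. With positive probability the walk leaves $U_{l,1,t_i}$ at a site where $|\xi_{s_i}|<w_i$ and $|\xi_{s_j}|<w_j$. It follows that
\begin{equation}\label{compare}
t_i|s_i-s_j|\le2w_j\qquad\text{and}\qquad\|\cdot\|_j\le3\|\cdot\|_i .
\end{equation}

Call $j$ \emph{regular} if $w_j\le K^{a(j-i)}w_i$ for all $j_0\le i\le j$. Let $j_1$ minimize $w_j/t_j^a$ over $j_0\le j\le2aj_0$. Then $j_1$ is regular. Moreover $t_{j_1}^{-a}\le w_{j_1}/t_{j_1}^a\le t_{2aj_0}^{-1}$ by \eqref{shape}, so $j_1\ge2j_0$. Put $j_2:=100aj_1$. The next lemma is our seed estimate.

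\begin{lem}\label{seed}
There are absolute constants $c_0>0$ and $m_0$ with the following property. Let $m\ge m_0$. If $\eps_0$ is small enough, depending only on $K$ and $m$, and $L$ is large, then $R_j[m,1]$ is $(c_0m,e^{-c_0m})$-good for every regular $j\ge2j_0$.
\end{lem}

We use this only for $m=K$ and for one absolute constant $m=m_1$, fixed in subsection \ref{ss:dich}. Write $\hat R_j:=R_j[K,1]$. If $j\ge j_1$ is regular, \eqref{iter} for $\hat R_j$ with $n=K$ gives $\psi_{j+1}(3K^2w_j,s_j)\le CK^2e^{-c_0K}\le0.1$. Thus $w_{j+1}\le K^3w_j$, and $j+1$ is regular too. By induction and \eqref{compare}, every $j\in[j_1,j_2]$ is regular, and
\begin{equation}\label{nested}
\hat R_j\text{ is }(c_0K,e^{-c_0K})\text{-good},\qquad \hat R_{j+1}\subset\hat R_j[K^4,K]\quad(j<j_2).
\end{equation}

The last two lemmas concern the regions which reflect the walk.

\begin{lem}\label{dich}
Let $j_1\le j\le j_2$ and $B\ge1$. At least one of the following holds.
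\begin{enumerate}
\item[(a)] For every $z$, with $\P$-probability at least $1-K^{-60}$, the walk from any $x\in z+\hat R_j$ leaves $x+\hat R_j$ through a lateral side with quenched probability at most $4e^{-B}$.
\item[(b)] For every $z$ and $n\ge K^{1/4}$, we have $\P\big(\min_{z+R_j}q_{nt_j}<e^{-Bn}\big)\le Ce^{-cn}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{escape}
The box $\hat R_{j_2}$ has escape bound $t_{j_2}^{1/2}$.
\end{lem}

\subsection{From a good box to the effective criterion}\label{ss:renorm}

We begin with one renormalization step.

\begin{lem}\label{step}
Let $N\ge K$, $n:=N^{1/4}$, $N^2\le W\le N^4$ and $B\ge\sqrt N$. Let $R=R(t,w,s)$ be a $(B,\eta)$-good box of mesh at most $N^{-1/2}$, and suppose that
\[
\P\Big(\min_{z+R}q_{nt}<e^{-BN/n}\Big)\le\zeta\qquad\text{for all }z.
\]
Then $R[W,N]$ is $\big((1-4/n)NB,\ N^{12}\eta^2+N^6\zeta\big)$-good.
\end{lem}

\begin{proof}
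We work in the coordinates of $R$. Cover $z+R[2W,2N]$ by at most $N^6$ translates of $R$, and let $Z$ be the set of sites in this region with $f_R>e^{-B}$. The values of $f_R$ on two translates whose centres are at distance at least $4$ are independent. Hence, outside an event of probability $N^{12}\eta^2+N^6\zeta$, the set $Z$ has diameter at most $6$ and $q_{nt}\ge e^{-BN/n}$ on $Z$. Fix such an environment and a starting site in $z+R[W,N]$, which we take as the origin.

Let $Y_0=0$. Let $Y_{k+1}$ be the site at which the walk next leaves $Y_k+R$ if $Y_k\notin Z$, and $Y_k+R[n^2,n]$ if $Y_k\in Z$. Let $\nu$ be the first $k$ at which $Y_k$ satisfies
\[
y\ge N,\qquad\text{or}\qquad y\le-N+2n,\qquad\text{or}\qquad|\xi|\ge W-2n^2 .
\]
If $y(Y_\nu)\ge N$, then the walk has left $R[W,N]$ through the top. Put
\[
\phi:=e^{-\theta y}\cosh(\theta'\xi),\qquad\theta:=(1-2/n)B,\qquad\theta':=B/(4n).
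\]
A step of $Y$ from a site outside $Z$ multiplies $\phi$ in expectation by at most
\[
e^{2\theta'}\big(e^{-\theta}+e^{-B}e^{\theta(1+n^{-2})}\big)\le2e^{-B/(2n)}\le1 .
\]
In particular $Y$ visits $Z$ before time $\nu$ with probability at most $1/\min_Z\phi$. A step from $Z$ ends at a site where $\phi\le e^{2Bn}\min_Z\phi$.

With probability at least $e^{-BN/n}$, a step from $Z$ either gains height $n$, or moves laterally by $n^2$ while losing less than $n$ in height. In both cases, if all later steps are exits through the top, then $Y$ never returns to $Z$. Indeed, each such step gains height at least $1$ and moves laterally by at most $2$. At most $2N$ of them occur before $\nu$, so this continuation has probability at least $1-2Ne^{-B}\ge1/2$. Given one visit to $Z$, the expected number of visits is therefore at most $2e^{BN/n}$. Consequently
\[
E_{0,\omega}\,\phi(Y_\nu)\le1+2e^{BN/n+2Bn}.
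\]
On $\{y(Y_\nu)<N\}$ we have $\phi(Y_\nu)\ge e^{\theta(N-2n)}$; for the lateral case note that $\theta'(W-2n^2)\ge3BN$. Markov's inequality gives
\[
f_{R[W,N]}(0)\le3e^{BN/n+2Bn-\theta(N-2n)}\le e^{-(1-4/n)NB}.\qedhere
\]
\end{proof}

\begin{lem}\label{crit}
Let $B\ge\sqrt K$. If some box of mesh at most $1/K$ is $(B,K^{-50})$-good and has escape bound $B$, then $(T)|l$ holds.
\end{lem}

\begin{proof}
Let $R=R(t,w,s)$ be this box. Put $N_k:=K^{(5/4)^k}$ and $\ell_k:=\prod_{i<k}N_i$, so that $\ell_k\le N_k^4$, and $\ell_k\ge N_k^{4/5}$ for $k\ge1$. We claim that $R[\ell_k^2,\ell_k]$ is $(B_k,\eta_k)$-good, where
\[
B_k:=B\ell_k\prod_{i<k}\big(1-4N_i^{-1/4}\big)\ge B\ell_k/2,\qquad\eta_k:=K^{-50(3/2)^k}.
\]
This holds for $k=0$. To pass from $k$ to $k+1$, apply Lemma \ref{step} with $N=N_k$ and $W=N_k^2$. The escape bound of $R$, used with $n=N_k^{1/4}\ell_k$, gives the last hypothesis of that lemma with $\zeta=C\ell_k^3\exp(-N_k^{1/8})$. Since $N_k^{12}\eta_k^2+N_k^6\zeta\le\eta_{k+1}$ for large $K$, the claim follows.

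Now let $k\to\infty$, with $\Lambda:=\ell_kt+2$ and $\tilde\Lambda:=\Lambda^{5/2}$. By \eqref{iter} with $n=2$, we have $\rho\le4e^{-B_k}$ outside an event of probability $C\eta_k$. By ellipticity, $\rho\le\kappa^{-2\Lambda}$ always. Take $\alpha:=10B_k^{-1}\log\Lambda$, which is $O(\Lambda^{-1}\log\Lambda)$. Then $\kappa^{-2\alpha\Lambda}$ grows at most polynomially in $\Lambda$, while $\eta_k$ decays faster than any power of $\Lambda$. Thus $\E\rho^\alpha\le5\Lambda^{-10}$ for large $k$, and Theorem \ref{eff} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss:proof}

Assume \eqref{hyp}, and suppose that $(T)|l$ fails. Put $B_j:=c_0K(K/4)^{j-j_1}$. We show by induction that
\begin{equation}\label{growth}
\hat R_j\text{ is }(B_j,K^{-50})\text{-good}\qquad\text{for }j_1\le j\le j_2 .
\end{equation}
For $j=j_1$ this follows from \eqref{nested}. Assume it for some $j<j_2$. By \eqref{nested} and \eqref{iter}, the last hypothesis of Lemma \ref{step} holds for $R=\hat R_j$ and $N=K$, with $\zeta=CKe^{-c_0K}$. Hence
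\[
R':=\hat R_j[K^4,K]\quad\text{is }(B,K^{-60})\text{-good},\qquad\text{where }B:=KB_j/2 .
\]
Apply Lemma \ref{dich} with index $j+1$ and this value of $B$.

Suppose (b) holds. The box $R'$ has the same height as $R_{j+1}$, and by \eqref{compare} it is covered by $CK^5$ translates of $R_{j+1}$. As $CK^5e^{-cn}\le e^{-\sqrt n}$ for $n\ge K^{1/4}$, the box $R'$ has escape bound $B$. Lemma \ref{crit} then gives $(T)|l$, contrary to our assumption.

So (a) holds. Since $\hat R_{j+1}\subset R'$, a walk which leaves $x+\hat R_{j+1}$ through the bottom also leaves $x+R'$ through the bottom. Hence $f_{\hat R_{j+1}}\le5e^{-B}\le e^{-B_{j+1}}$ on $z+\hat R_{j+1}$, outside an event of probability $2K^{-60}$. This proves \eqref{growth}.

Finally $B_{j_2}\ge t_{j_2}^{1/2}$. By \eqref{growth} and Lemma \ref{escape}, the box $\hat R_{j_2}$ satisfies the hypotheses of Lemma \ref{crit}. This contradiction proves the theorem. \qed

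\begin{proof}[Proof of Corollary \ref{cor}]
The implications (e)$\Rightarrow$(d)$\Rightarrow$(b)$\Rightarrow$(a) are immediate, and (a)$\Rightarrow$(e) follows from Theorem \ref{main}. Under (c), $\inf_nX_n\cdot l$ is a.s.\ finite, which gives (b). Finally (e) implies ballisticity in direction $l$ by \cite{Sz01}, and hence (c).
\end{proof}

\section{Quenched exit estimates}\label{s:exit}

Subsection \ref{ss:paths} collects some facts about planar paths. The four subsections after it prove Lemmas \ref{poly}--\ref{escape} in turn.

\subsection{Crossing paths}\label{ss:paths}

All paths are nearest neighbour paths. Two paths whose polygonal interpolations intersect have a common site. We use this together with two further facts.

\medskip\noindent
(P1) Let $D$ be finite, and let $g(x)$ be the quenched probability of reaching a set $F$ no later than $T_D$. If $g(x)>0$, there is a path from $x$ to $F$ along which $g\ge g(x)$, and which lies in $D$ except possibly for its last site. This is the maximum principle.

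\medskip\noindent
(P2) Let $\Sigma$ be a horizontal strip, that is, a set defined by an interval of heights. Call a column $\{u<\xi_s<u'\}$ a \emph{$p$-barrier} for $\Sigma$ if, from some site on one side of $\Sigma$, the walk reaches the other side within a given finite part of the column with quenched probability at least $p$. A walk which crosses the column inside $\Sigma$ must meet the path provided by (P1). From there it leaves $\Sigma$ before it leaves the column with probability at least $p$. Hence a walk crosses $n$ disjoint $p$-barriers without leaving $\Sigma$ with quenched probability at most $(1-p)^n$.

\medskip
The \emph{chord} of a finite path is the difference of its endpoints.

\begin{lem}\label{chord}
If the paths $\pi,\pi'$ have chords $u,u'$, then $\pi-\pi':=\{x-x':x\in\pi,\ x'\in\pi'\}$ has at least $|\det(u,u')|$ elements.
\end{lem}

\begin{proof}
Assume $\det(u,u')\ne0$. For every $x\in\Z^2$, the bi-infinite paths $\pi+\Z u$ and $x+\pi'+\Z u'$ stay within bounded distance of two non-parallel lines, so they meet. Thus $\pi-\pi'$ meets every coset of $\Z u+\Z u'$, and there are $|\det(u,u')|$ cosets.
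\end{proof}

\subsection{Proof of Lemma \ref{poly}}

In this subsection $\xi=\xi_0$ and $y$ are not rescaled, $\beta:=10^{-3}$ and $H\ge10^5$. Let $\tau_H$ be the first time at which the heights visited span an interval of length $H$. Let $W(H)$ be the least integer $W\ge H$ with $P_0(\max_{n\le\tau_H}|\xi(X_n)|<W)\ge0.9$. By ellipticity, $W(10^5)$ is bounded in terms of $\kappa$. Since $T_{U_{l,1,t}}\le\tau_{2t}$, it suffices to prove that
\begin{equation}\label{double}
W((1+\beta)H)\le CW(H).
\end{equation}

\emph{Step 1: barriers.} Suppose that $W\ge H$ and $P_0(\max_{n\le\tau_H}|\xi(X_n)|<W)\ge p$. We claim that for each $\eta>0$ there is an integer $M=M(p,\eta)$ such that, for every horizontal strip $\Sigma$ of height $(1-\beta)H$ and every $u\in\R$,
\begin{equation}\label{leak}
\E\sup_{x:\,|\xi(x)-u|\le1}P_{x,\omega}\big(|\xi-u|\text{ reaches $MW$ before the walk leaves }\Sigma\big)\le\eta .
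\end{equation}
By time $\tau_H$ the walk has crossed, upwards or downwards, one of $C$ fixed strips of height $(1-\beta/2)H$. So for one such strip and one direction, it does so inside $\{|\xi|<W,\ |y|<H+2\}$ with annealed probability at least $2p'$, where $p':=cp$. The column $\{|\xi|<W\}$ is then a $p'$-barrier for this strip with $\P$-probability at least $p'$. On each side of $u$, place $\lfloor M/4\rfloor$ disjoint translates of this column so that the translated strips cover $\Sigma$. By independence and (P2), the left side of \eqref{leak} is at most $2(1-p'^2)^{\lfloor M/4\rfloor}$. This proves the claim.

Up to time $\tau_{(1-3\beta)H}$ the walk lies in one of $C$ fixed strips of height $(1-\beta)H$. Under the assumption of this step, \eqref{leak} therefore gives
\begin{equation}\label{upgrade}
W((1-3\beta)H)\le C(p)\,W .
\end{equation}

\emph{Step 2: long lateral runs.} Now let $W:=W(H)$. Let $M$ be a large absolute integer, and let $\sigma_k$ be the first time at which $|\xi|\ge kMW$. We may assume $W((1+\beta)H)>200MW$, since otherwise \eqref{double} holds. Then there is a strip $S$ of height $(1+3\beta)H$ in which the walk stays up to $\sigma_{200}$ with probability at least $c'$. Here $c'>0$ is absolute and does not depend on $M$.

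Let $S^+$ and $S^-$ be the top and bottom parts of $S$ of height $4\beta H$. Call the walk a \emph{run} if it stays in $S$ up to $\sigma_{200}$, and visits both $S^+$ and $S^-$ during each of $[0,\sigma_1]$ and $[\sigma_1,\sigma_2]$. Take $M=M(0.9,c'/12)$. By \eqref{leak} for the strips $S\setminus S^\pm$, the walk is a run with probability at least $c'/2$.

Let $X$ and $Y$ be independent with law $P_0$, and suppose both are runs. Let $\pi$ be the piece of $X$ from $\sigma_{100}$ until $\xi$ has changed by $20MW$. Let $\pi'$ be a piece of $Y[0,\sigma_1]$ joining $S^+$ and $S^-$. By Lemma \ref{chord}, the set $\pi-\pi'$ has at least $17MWH$ elements. Its lateral extent is at most $43MW$, so at most $10MWH$ of its elements have $|y|\le H/10$. All its elements lie in $\{78MW\le|\xi|\le122MW,\ |y|\le2H\}$, which contains at most $CMWH$ sites. Hence this set contains a deterministic $z$ with $|y(z)|>H/10$ such that
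\[
X\text{ and }Y\text{ are runs and }\pi\cap(z+\pi')\ne\emptyset
\]
with probability at least an absolute constant $p>0$. We treat the case $y(z)>0$; in the other case exchange $S^+$ and $S^-$.

\emph{Step 3: switching paths.} Put $D:=\{|\xi|<200MW,\ |y|<3H\}$ and $F:=z+S^+$. Let $Y'$ be the translate by $z$ of $Y$, stopped at the first visit of $Y$ to $S^+$ after $\sigma_1$. With probability at least $p$ the following event occurs:
\begin{quote}
$Y'$ stays in $D$ and ends in $F$; and $X$ meets $Y'$ for the first time after visiting $S^-$ and before leaving $D$.
\end{quote}
Before this meeting $X$ uses only transitions at sites which $Y'$ does not visit. So the event has the same probability when the two walks move independently in one common environment.

Let $g$ be the quenched probability of reaching $F$ before leaving $D$. The probability that $Y'$ visits a site with $g<p/2$ and then ends in $F$ without leaving $D$ is at most $p/2$. Thus, with probability at least $p/2$, the walk $X$ visits $S^-$ and then a site with $g\ge p/2$ before leaving $D$. By the quenched strong Markov property, with probability at least $p^2/4$ it visits $S^-$ and then $F$ before leaving $D$. Its heights then span more than $1.09H$. Now \eqref{upgrade}, with $1.09H$ and $200MW$ in place of $H$ and $W$, gives \eqref{double}. \qed

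\subsection{The seed estimate: proof of Lemma \ref{seed}}

For $i\ge j_0$, tile the plane by half-open unit squares in the coordinates of $R_i$, and call them \emph{$i$-cells}. For an $i$-cell $Q$ and $\Gamma\subset\Z^2$ let
\[
\hit_i(Q,\Gamma):=\frac1{|Q\cap\Z^2|}\sum_{x\in Q}P_{x,\omega}\big(X\text{ visits $\Gamma$ by the first time that }\|X-x\|_i\ge6\big).
\]
This depends only on the environment \emph{outside} $\Gamma$ and within distance $7$ of $Q$.

\begin{lem}\label{hitting}
There is an absolute $c_1\in(0,1)$ such that the following holds. If a deterministic set $\Gamma$ contains a path from $z$ to a site at $\|\cdot\|_i$-distance at least $1$ from $z$, then some $i$-cell $Q$ within distance $10$ of $z$ satisfies
\[
\P\big(\hit_i(Q,\Gamma)\ge c_1\big)\ge c_1 .
\]
\end{lem}

\begin{proof}
Use the coordinates of $R_i$. Let $\pi$ be the path stopped when it first reaches distance $1$ from $z$, and let $u=(u_\xi,u_y)$ be its chord. We claim that, with $P_0$-probability at least $0.1$, the walk reaches a site with $|\det(u,X_n)|\ge1/8$ before it reaches distance $6$.

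If $|u_y|<1/4$, then $|u_\xi|\ge1$, and any exit from $R_i$ through the top will do. If $|u_y|\ge1/4$, put $s:=u_\xi/u_y$, so that $|s|\le4.1$. By the second statement in \eqref{shape}, with probability at least $0.1$ the walk reaches $|\xi-sy|\ge1/2$ by the time it leaves $\{|y|<1\}$. Up to that moment it stays within distance $5$. This proves the claim.

The change of coordinates divides determinants by $t_iw_i$. By Lemma \ref{chord} and translation invariance,
\[
\sum_xP_x\big(X\text{ visits $\pi$ before }\|X-x\|_i\ge6\big)\ge t_iw_i/80 .
\]
Only sites within distance $8$ of $z$ contribute, and they lie in at most $C$ cells. One of these cells has $\E\hit_i(Q,\Gamma)\ge2c_1$, and the lemma follows since $\hit_i\le1$.
\end{proof}

Now fix a regular $j\ge2j_0$. Use the coordinates of $R_j$, with the origin moved to an arbitrary point of $\R^2$. Let
\[
S:=\{-0.3<y<0.1\},\qquad Q_*:=\{|\xi|\le1,\ |y|\le0.05\},
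\]
and let $h(x)$ be the quenched probability of leaving $S$ through the bottom. By \eqref{hyp},
\begin{equation}\label{mean}
\E h(x)\le p_l(t_j/5)\le\eps_0\qquad\text{whenever }y(x)\ge-0.1 .
\end{equation}
Steps 1--3 show that for each $\lambda\in(0,1)$, if $\eps_0$ is small depending on $K$ and $\lambda$, and $L$ is large, then
\begin{equation}\label{locmax}
\P\Big(\max_{Q_*}h\ge\lambda\Big)\le\lambda .
\end{equation}

\emph{Step 1: lateral confinement.} For $b\in\Z$ let $x_b:=(3b,-0.09)$. By \eqref{shape}, the events $\{f_{R_j}(x_b)\le1/2\}$ have probability at least $0.6$, and they are independent. Suppose that $f_{R_j}(x_b)\le1/2$ and $h(x_b)\le\lambda/8$. The walk from $x_b$ visits $\{h\ge\lambda/2\}$ by time $T_S$ with probability at most $1/4$. So there is a path in $x_b+R_j$, from $x_b$ to the top of $S$, on which $h<\lambda/2$.

Choose $n$ with $2(0.4)^n\le\lambda/4$. By \eqref{mean}, outside an event of probability $\lambda/4+16n\eps_0/\lambda$ there are such paths for some $b\in[1,n]$ and some $b\in[-n,-1]$. In that case
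\begin{equation}\label{confine}
\text{every path in $\{h\ge\lambda/2,\ |y|\le0.08\}$ which starts in $Q_*$ stays in }\{|\xi|\le3n+2\}.
\end{equation}
Put $\mathcal R:=\{|\xi|\le3n+30,\ |y|\le0.09\}$.

\emph{Step 2: trajectories are hit at every scale.} Let $k$ be a large integer depending on $K$ and $\lambda$. Regard single sites as $(j_0-1)$-cells, with $\hit_{j_0-1}(\{x\},\Gamma):=1_\Gamma(x)$. For $j_0-1\le i<j-k$ put
\[
r:=j-i,\qquad\mu_i:=K^{r/2},\qquad\theta_i:=2^{-r-1}\lambda .
\]
Let $\tau_i$ be the first time at which $\|X-X_0\|_{i+1}\ge\mu_i$. Call the path $X[0,\tau_i]$ \emph{visible} if some $(i+1)$-cell $Q$, at $\|\cdot\|_{i+1}$-distance at least $30$ from $X_0$, has $\hit_{i+1}(Q,X[0,\tau_i])\ge c_1$.

Fix a possible value $\pi$ of this path. Its quenched probability depends only on the environment on $\pi$, while its visibility depends only on the environment off $\pi$. Apply Lemma \ref{hitting} at the first sites of $\pi$ at distances $50,100,150,\dots$ from $X_0$. The resulting events depend on disjoint sets of sites. Hence, for every $x$,
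\[
P_x\big(X[0,\tau_i]\text{ is not visible}\big)\le(1-c_1)^{\mu_i/50-2}.
\]

At most $CnK^{2ar}$ of the $i$-cells meet $\mathcal R$. For $i\ge j_0$ this follows from \eqref{compare} and the regularity of $j$. For $i=j_0-1$ it follows from $t_jw_j\le t_j^a$ and $r\ge j/2$. By Markov's inequality, outside an event of probability
\[
\sum_{r>k}Cn\lambda^{-1}2^rK^{2ar}e^{-cK^{r/2}}\le\lambda/4,
\]
we have, for all $j_0-1\le i<j-k$ and all $i$-cells $Q$ meeting $\mathcal R$,
\begin{equation}\label{visible}
\frac1{|Q\cap\Z^2|}\sum_{x\in Q}P_{x,\omega}\big(X[0,\tau_i]\text{ is not visible}\big)<c_1\theta_i .
\end{equation}

\emph{Step 3: from one bad site to many.} Assume \eqref{confine} and \eqref{visible}, and suppose that $h(x_*)\ge\lambda$ for some $x_*\in Q_*$. Starting from $\lambda_{j_0-1}:=\lambda$ and $y_{j_0-1}:=0.05$, define
\[
\lambda_{i+1}:=\lambda_i-\theta_i,\qquad y_{i+1}:=y_i+3\mu_it_{i+1}/t_j .
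\]
For large $k$ we have $\lambda_i\ge\lambda/2$ and $y_i\le0.08$ for all $i\le j-k$. Let $\Gamma_i$ be the connected component of $x_*$ in $\{h\ge\lambda_i,\ |y|\le y_i\}$. We claim that for each $i\le j-k$ there is an $i$-cell $Q_i$ with
\begin{equation}\label{spread}
\hit_i(Q_i,\Gamma_i)\ge c_1 .
\end{equation}
By \eqref{confine} and \eqref{compare}, any such cell lies in $\mathcal R$.

For $i=j_0-1$ take $Q_i=\{x_*\}$. Suppose \eqref{spread} holds for some $i<j-k$, and start the walk at a uniformly chosen site of $Q_i$. With probability at least $c_1$ it visits $\Gamma_i$ at a time $\sigma$ up to which $\|X-X_0\|_{i+1}\le21$; here we used \eqref{compare}. On this event the walk stays in $\{|y|\le y_{i+1}\}\subset S$ up to $\tau_i$. So $h(X_{\,\cdot})$ is a martingale on $[\sigma,\tau_i]$ with values in $[0,1]$ and initial value at least $\lambda_i$. By optional stopping, it stays at or above $\lambda_{i+1}$ with conditional probability at least $\theta_i$. In that case $X[\sigma,\tau_i]\subset\Gamma_{i+1}$.

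By \eqref{visible}, some trajectory with these properties is visible. Let $Q_{i+1}$ be a cell as in the definition of visibility. The sites of the trajectory counted in $\hit_{i+1}(Q_{i+1},\cdot)$ are at distance at least $23$ from $X_0$, so they belong to $X[\sigma,\tau_i]$. This proves \eqref{spread} for $i+1$.

For $i=j-k$, the walks counted in \eqref{spread} stay in $S$ until they reach $\Gamma_i$. By the regularity of $j$,
\[
\sum_{x\in\mathcal R}h(x)\ge\tfrac12c_1\lambda\,|Q_{j-k}\cap\Z^2|\ge c\lambda K^{-(a+1)k}t_jw_j .
\]
By \eqref{mean}, the left side has expectation at most $Cn\eps_0t_jw_j$. So this inequality has probability at most $CnK^{(a+1)k}\eps_0/\lambda$. Adding the exceptional probabilities of Steps 1 and 2 and taking $\eps_0$ small, we obtain \eqref{locmax}.

\emph{Step 4: conclusion.} Let $x_b':=(3b,-0.4)$. If $f_{R_j}(x'_b)\le1/2$, the column containing $x'_b+R_j$ is a $\frac12$-barrier for $S$. These events are independent and have probability at least $0.6$. So, outside an event of probability $2e^{-cm}$, there are at least $cm$ such barriers with $1\le b\le m/200$, and at least $cm$ with $-m/200\le b\le-1$.

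Combine (P2) with \eqref{locmax} for $\lambda=e^{-m}$. Outside an event of probability $3e^{-cm}$, the walk from any site of $Q_*$ leaves $S$ through the top, having moved laterally by at most $m/40$, with probability at least $1-3e^{-cm}$. In doing so it gains at least $0.05$ in height and never drops by $0.36$.

At most twenty such moves take the walk from $x$ out of $x+R_j[m,1]$ through the top. For all $x$ in a given translate of $R_j[m,1]$, these moves start in a region covered by $Cm$ translates of $Q_*$. A union bound shows that $R_j[m,1]$ is $(c_0m,e^{-c_0m})$-good for $m\ge m_0$. The constants $c_0$ and $m_0$ come from this step only and do not depend on $K$. \qed

\subsection{Proof of Lemma \ref{dich}}\label{ss:dich}

Let $\delta>0$ be a small absolute constant, specified in Case 2. We use the coordinates of $R_j[400m_1,5]$. Let $V$ be the event that, from every site $x\in[-10,10]^2$, the walk leaves
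\[
x+(-0.1,0.1)\times(-\tfrac14,3)
\]
through the top with probability at least $1/2$. By Lemma \ref{seed} and \eqref{iter} with $n=15$, we can fix the absolute constant $m_1$ so that $\P(V)\ge1-\delta/4$.

Let $H:=(0,8)\times(1,2)$. Let $g_\to(x)$ and $g_\leftarrow(x)$ be the quenched probabilities of leaving $H$ through its right and left side. Define
\[
\chi_\to:=\max_{x\in H,\ \xi(x)\le1}g_\to(x),\qquad\chi_\leftarrow:=\max_{x\in H,\ \xi(x)\ge7}g_\leftarrow(x).
\]

\emph{Case 1: both $\P(\chi_\to<e^{-B})$ and $\P(\chi_\leftarrow<e^{-B})$ exceed $\delta/2$.} We prove (a). Call a translate of $H$ a \emph{right wall} if the correspondingly translated environment satisfies $V$ and $\chi_\to<e^{-B}$. Define \emph{left walls} likewise. Each property has probability at least $\delta/4$.

Consider translates of $H$ centred at the height of $z$. They have height $5t_j$, so they cover the strip $\Sigma$ of points whose height is within $2t_j$ of that of $z$. Divide the lateral range of $z+R_j[2K,1]$ into sixteen equal intervals. Each contains $cK$ translates of $H$ which depend on disjoint sets of sites. With probability at least $1-32(1-\delta/4)^{cK}\ge1-K^{-60}$, every interval contains a wall of each kind.

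Let $x\in z+\hat R_j$. To leave $x+\hat R_j$ on the right, the walk must traverse a right wall, determined by $x$ and $\omega$, without leaving $\Sigma$. In the coordinates of this wall, let an attempt begin when the walk enters $\{1/2\le\xi\le1\}$, and end when it leaves the wall. An attempt ends on the right side with probability at most $e^{-B}$. By $V$, the walk leaves $\Sigma$ during the attempt with probability at least $1/2$. The expected number of attempts made inside $\Sigma$ is thus at most $2$, and the wall is traversed with probability at most $2e^{-B}$. The left side is treated in the same way, and (a) follows.

\medskip
\emph{Case 2: $\P(\chi_\to\ge e^{-B})\ge1-\delta/2$, or the same holds for $\chi_\leftarrow$.} We prove (b) in the first situation; for the second, reflect the construction. Move the origin to $z$. Put $v_1:=(3,3)$ and $v_2:=(5,3)$. Call $v\in\Z v_1+\Z v_2$ \emph{open} if $V$ and $\chi_\to\ge e^{-B}$ hold for the environment translated by $v$. Each vertex is open with probability at least $1-\delta$, and the range of dependence is an absolute constant. Let $D_v:=v+[1.5,2.5]\times[-\frac14,\frac14]$.

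We claim that if $v$ is open and $i\in\{1,2\}$, then from every site of $D_v$ the walk reaches $D_{v+v_i}$ inside $v+(-10,10)^2$ with probability at least $e^{-B}/4$. Take $v=0$. By (P1) there is a path $\pi$ in $H$, from $\{\xi\le1\}$ to the right side, on which $g_\to\ge e^{-B}$. By (P1) and $V$ there is also a path $\pi'$ from $(2i+3,0)$ up to height $3$, within lateral distance $0.15$ of its starting point, from every site of which $D_{v_i}$ is reached with probability at least $1/2$. A walk from $D_0$ which rises as described in $V$ meets $\pi$, at a site with $\xi\le2.6$. If it then leaves $H$ on the right, it meets $\pi'$. The three probabilities multiply to at least $e^{-B}/4$, which proves the claim.

Identify $\Z v_1+\Z v_2$ with $\Z^2$, and let $k:=\lfloor n/100\rfloor$. For small $\delta$, outside an event of probability $Ce^{-k}$, both rectangles
\[
[-2k,10k]\times[-2k,-k]\qquad\text{and}\qquad[-2k,-k]\times[-2k,10k]
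\]
are crossed lengthwise by open paths with steps $v_1,v_2$. This is the contour argument for oriented percolation \cite[Section 10]{Du84}. Indeed, if the first rectangle is not crossed, the set reachable from its left side is bounded by a dual path from bottom to top, of some length $r\ge k$. Every northward or westward edge of this dual path borders a closed vertex, and these edges number at least $r/14$. The probability is thus at most $\sum_{r\ge k}Ck3^r\delta^{cr}$.

The two open paths meet at a vertex $v\in[-2k,-k]^2$. Start from one site of $D_v$ and follow each open path, applying the claim and (P1) at each step. This yields two paths in $\Z^2$ with a common starting site. They stay above height $-12k-11$, end above height $23k$, and pass on opposite sides of $z+R_j$. From any of their sites, the walk reaches height $23k$ without going below $-12k-11$ with probability at least
\[
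(e^{-B}/4)^{13k}\ge e^{-Bn}.
\]
A walk from $z+R_j$ must meet one of these paths, or reach height $23k$, before it can go below $-12k-11$. In the present coordinates $nt_j$ corresponds to $n/5$, which lies between $12k+12$ and $23k-1$. Hence $q_{nt_j}\ge e^{-Bn}$ on $z+R_j$, and (b) holds. \qed

\subsection{Proof of Lemma \ref{escape}}\label{ss:escape}

Here heights are not rescaled. Put $t:=t_{j_2}$, and let $u$ be the $P_0$-probability of reaching height $t$ without visiting negative heights.

\emph{Step 1: $u\ge t^{-1/20}$.} Let $\sigma_{j_1}:=0$, and for $j>j_1$ let $\sigma_j$ be the first time at which the height is at least $2t_j$. Say that \emph{stage $j$ succeeds} if
\[
y(X_n)>y(X_{\sigma_j})-t_j\quad\text{and}\quad\|X_n-X_{\sigma_j}\|_j\le4K^2\qquad\text{for all }n\in[\sigma_j,\sigma_{j+1}].
\]
Let $F_j(x')$ be the quenched probability that stage $j$ fails when it begins at $x'$. By \eqref{nested} and \eqref{iter}, we have $\E F_{j_1}(0)\le1/4$. In the same way, for $j_1<j<j_2$ and every $x$,
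\begin{equation}\label{stage}
\E\max\big\{F_j(x'):\|x'-x\|_j\le12K^2,\ y(x')\ge2t_j\big\}\le K^Ce^{-c_0K}\le\tfrac14 .
\end{equation}
The maximum depends only on the environment above height $t_j$. It is therefore independent of the walk up to $\sigma_{j-1}$.

Let $b_j$ be the annealed probability that stages $j_1,\dots,j-1$ all succeed. Then $b_{j_1}=1$ and $b_{j_1+1}\ge3/4$. If stage $j-1$ succeeds, \eqref{compare} gives $\|X_{\sigma_j}-X_{\sigma_{j-1}}\|_j\le12K^2$. So \eqref{stage} with $x=X_{\sigma_{j-1}}$ yields
\[
b_j-b_{j+1}\le b_{j-1}/4\qquad(j_1<j<j_2).
\]
By induction $b_{j+1}\ge b_j/2$, and so $b_{j_2}\ge2^{-j_2}\ge t^{-1/40}$.

If all stages succeed, a lowest site of $X[0,\sigma_{j_2}]$ is visited in the first stage. There are at most $CK^4t_{j_1}^a\le t^{1/40}$ possibilities for this site. By the quenched Markov property at the first visit to it, each possibility has annealed probability at most $u$. Hence $u\ge t^{-1/20}$.

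\medskip
\emph{Step 2: restarts.} For $h\in\Z$, let $\mathcal F_h$ be generated by the environment at heights less than $h$. We define integer stopping levels $h_i$ and $\mathcal F_{h_i}$-measurable probability measures $\nu_i$ on sites with height in $[h_i,h_i+1)$, beginning with $h_0:=0$ and $\nu_0:=\delta_0$.

For $h\ge h_i$, let $M_i(h)$ be the quenched probability that the walk started from $\nu_i$ reaches height $h$ without going below $h_i$. This is $\mathcal F_h$-measurable and non-increasing in $h$. We have $M_i(h_i)=1$, and $M_i(h+1)\ge\kappa^2M_i(h)$ by ellipticity. Let $h_{i+1}$ be the first $h>h_i$ such that $M_i(h)<u/2$ or $h=h_i+t$. Let $\nu_{i+1}$ be the law of the site at which this height is first reached, conditioned on the event defining $M_i(h_{i+1})$. Then
\[
M_i(h_{i+1})\ge\kappa^2u/2 .
\]

The environment at heights at least $h_i$ is independent of $\mathcal F_{h_i}$, so $\E(M_i(h_i+t)\mid\mathcal F_{h_i})\ge u$. With conditional probability at least $u/2$ we therefore have $M_i(h_i+t)\ge u/2$, and then $h_{i+1}=h_i+t$.

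Let $r:=\lceil nt^{1/10}\rceil$. The number of $i<r$ with $h_{i+1}=h_i+t$ dominates a binomial variable of mean at least $nt^{1/20}/2$. Outside an event of probability $\exp(-cnt^{1/20})$ it is at least $n$. In that case $h_r\ge nt$, and for large $L$,
\[
q_{nt}(0)\ge(\kappa^2u/2)^r\ge\exp(-nt^{1/2}).
\]
A translate of $\hat R_{j_2}$ contains at most $t^{a+1}$ sites, and $t^{a+1}\exp(-cnt^{1/20})\le e^{-\sqrt n}$ for large $L$. A union bound completes the proof. \qed

\end{document}
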